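\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{remark} \newtheorem{remark}[theo]{Remark}
\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\epsilon}
\newcommand{\cjg}{\langle}
\newcommand{\cjd}{\rangle}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\def\qed{\hfill$\square$\medskip}

\begin{document}
\title[Spectral gap with cusps]{Essential spectral gap and Selberg zeta function for hyperbolic manifolds with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every geometrically finite hyperbolic manifold $X=\Gamma\backslash\hh^{n+1}$ of infinite volume has only finitely many resonances in some half-plane $\Re(\la)>\frac n2-\beta$, with $\beta>0$. Cusps of any rank are allowed and nothing is assumed on the dimension of the limit set. In particular, the Selberg zeta function of a surface with cusps and funnels has finitely many zeros in such a half-plane. In the presence of cusps the limit set may fail to be porous. We replace porosity by an uncertainty principle for sets having holes at only a proportion of the scales, and we show that slowly decaying resonant states cannot spend much time in the cusps.
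\end{abstract}
\maketitle

\section{Introduction}

The non-real zeros of the Selberg zeta function $Z(\la)$ of a hyperbolic manifold $X=\Gamma\backslash\hh^{n+1}$ are spectral data of the Laplacian. In finite volume, Selberg's Weyl law puts infinitely many of them in every strip around the line $\Re(\la)=n/2$. In infinite volume they are the resonances, that is the poles of the continued resolvent
\[R(\la)=(\Delta_X-\la(n-\la))^{-1}.\]
This was shown by Patterson-Perry \cite{PP} and Bunke-Olbrich \cite{BO} for convex co-compact manifolds, and by Borthwick-Judge-Perry \cite{BJP} for geometrically finite surfaces. For convex co-compact manifolds of even dimension, Guillarmou \cite{G} showed that they are also the non-real poles of a regularized scattering determinant, whose phase on the critical line obeys a Weyl law. These results identify the zeros but do not say how close to the critical line they can be. One says that $X$ has an \emph{essential spectral gap} if, for some $\beta>0$, only finitely many resonances satisfy $\Re(\la)>n/2-\beta$.

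Let $\delta$ be the dimension of the limit set $\Lambda$. If $\delta<n/2$, a gap follows from the convergence of Poincar\'e series. Bourgain-Dyatlov \cite{BD} proved that all convex co-compact surfaces have a gap, using the reduction of Dyatlov-Zahl \cite{DZa} to a fractal uncertainty principle. Cohen \cite{Co} proved a higher dimensional uncertainty principle for sets which are porous on lines. Gaps have since been obtained for quasi-Fuchsian groups \cite{JZZ} and for some complex hyperbolic quotients \cite{Cu}, and explicit gaps for surfaces with $\delta$ near $1/2$ are given in \cite{CD}. All these works exclude cusps.

Cusps change the problem in two ways. The trapped set is no longer compact, so a wave may avoid escaping by spending its time far up the cusps (for the question of escape of mass in finite area, see \cite{CLT}). Moreover, near a parabolic point of maximal rank $\Lambda$ looks like an inverted lattice. It is then not porous, and lattices are precisely the sets for which uncertainty principles fail. For surfaces, a cusp also forces $\delta>1/2$.\\

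The resolvent of a geometrically finite manifold continues meromorphically to $\cc$, by Mazzeo-Melrose \cite{MM} when there are no cusps, by Guillop\'e-Zworski \cite{GZ} for surfaces, and by Guillarmou-Mazzeo \cite{GM} in general. Our main result is

\begin{theo}\label{main}
Let $X=\Gamma\backslash\hh^{n+1}$, $n\geq1$, be a geometrically finite hyperbolic manifold of infinite volume. There exists $\beta>0$ such that $R(\la)$ has finitely many poles in $\{\Re(\la)>\frac n2-\beta\}$.
\end{theo}

As far as we know, this is new already for surfaces with one cusp. By passing to a torsion free subgroup of finite index, it applies to the Hecke groups generated by $z\mapsto z+w$ and $z\mapsto-1/z$ with $w>2$, and to the Apollonian group.

\begin{cor}\label{zeta}
Let $X$ be as in Theorem \ref{main}, with $\beta$ small enough.
\begin{enumerate}
\item The continued Poincar\'e series $\sum_{\gamma\in\Gamma}e^{-\la d(m,\gamma m')}$ has finitely many poles in $\Re(\la)>\frac n2-\beta$.
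\item If $n=1$, then $Z(\la)$ has finitely many zeros in $\Re(\la)>\frac12-\beta$.
\end{enumerate}
\end{cor}

One ingredient is an uncertainty principle in which the holes are required only at some scales, depending on the point. We say that $E\subset\rr^n$ is \emph{$\nu$-porous at $(x,r)$} if there is $x'$ with $|x'-x|\leq r/\nu$ and $B(x',\nu r)\cap E=\emptyset$. It is \emph{$\nu$-line porous at $(x,r)$} if every line through $x$ contains such a point $x'$. Let $E(h)$ be the $h$-neighbourhood of $E$ and let $\mc F_h$ be the unitary operator with kernel $(2\pi h)^{-n/2}e^{-ix\cdot y/h}$. We set
\[\rho_L(E_+,E_-):=\|1_{E_+(h)}\mc F_h1_{E_-(h)}\|_{L^2\to L^2},\qquad h=e^{-L}.\]

\begin{theo}\label{fup}
For $\nu,\eta>0$ there are $c,C>0$ with the following property. Let $p,q\in[0,1]$ satisfy $p+q\geq1+\eta$. Suppose that for each $x\in E_+$ there are at least $pL$ integers $j\in[0,L]$ such that $E_+$ is $\nu$-line porous at $(x,e^{-j})$. Suppose that for each $y\in E_-$ there are at least $qL$ integers $j\in[0,L]$ such that $E_-$ is $\nu$-porous at $(y,e^{-j})$. Then $\rho_L(E_+,E_-)\leq Ce^{-cL}$.
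\end{theo}

The case $p=q=1$ contains the uncertainty principles of \cite{BD,Co}. Two balls of radii $h^p$ and $h^{1-p}$ show that the condition $p+q>1$ is sharp. The hypothesis is a form of the mean porosity of Koskela-Rohde \cite{KR}.\\

Let us describe the proof of Theorem \ref{main}. A resonant state of frequency $T$ gives a mass to each geodesic segment of length $\tau=\log T$. When the segment slides along the flow, the piece gained at the front and the piece lost at the back are related by a Fourier transform. This is in the spirit of \cite{DZa,DZw}. If $\Re(\la)$ is close to $n/2$, almost no mass can be lost in this process. We show that each ascent into a cusp must then be preceded, a time $\tau$ earlier, by another ascent. For the segments which spend the most time in the cusps, the ascents must therefore repeat periodically. This is ruled out by an oscillatory integral estimate, which expresses that an inverted lattice is not a lattice.

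Outside the cusps we use Theorem \ref{fup}. As in the work of Kim-Miller \cite{KM} on compact manifolds, line porosity fails only near totally geodesic submanifolds. For $n\geq2$ we treat these with a finiteness theorem of Lee-Oh \cite{LO} and the fractal restriction estimates of Wolff \cite{W} and Du-Zhang \cite{DuZ}.

\begin{remark}
The proof uses compactness. It gives no value for $\beta$, and we do not claim a bound for the resolvent in the strip.
\end{remark}

Section 2 contains the harmonic analysis and Section 3 applies it to limit sets. Theorem \ref{main} is proved in Section 4 and Corollary \ref{zeta} in Section 5. An estimate very high in the cusps is postponed to the Appendix.\\

\textbf{Notations}: $B_r$ is the ball $B(0,r)$ of $\rr^n$ and $|\cdot|$ also denotes Lebesgue measure. The letters $c,C$ are positive constants which may change from line to line. By \emph{Vitali's lemma} we mean that a finite family of intervals has a disjoint subfamily covering at least half of its union.

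\section{Uncertainty principles}

\subsection{Splitting the scales}
The quantity $\rho_L$ is at most $1$. It is subadditive and translation invariant in each set, so thickening a set by $Ch$ changes it by a bounded factor. The Hilbert-Schmidt norm gives
\begin{equation}\label{hs}
\rho_L(E_+,E_-)^2\leq h^{-n}|E_+(h)|\,|E_-(h)|.
\end{equation}
For an interval $I=[t_1,t_2]\subset[0,L]$ we define
\[\rho_I(E_+,E_-):=\sup_{x,y}\rho_{|I|}\Big(e^{t_1}\big(E_+\cap B(x,e^{-t_1})\big),\ e^{L-t_2}\big(E_-\cap B(y,e^{t_2-L})\big)\Big),\]
and we call the two sets on the right the \emph{rescaled pieces} of $E_\pm$.

\begin{lem}\label{product}
If $E_\pm\subset B_3$ and $I_1,\dots,I_k\subset[0,L]$ are disjoint intervals, then $\rho_L\leq C^{k+1}\rho_{I_1}\cdots\rho_{I_k}$, where $C$ depends only on $n$.
\end{lem}
\textsl{Proof}: this is a continuous form of the submultiplicativity in \cite{DJ}. By induction and rescaling, it suffices to show $\rho_L\leq C\rho_{[0,t]}\rho_{[t,L]}$. Let $f$ have spectrum in $e^LE_-(h)$, and cover $E_+(h)$ by grid cubes $Q$ of side $e^{-t}$. Take rescaled translates $\psi_Q$ of a fixed Schwartz function, with $|\psi_Q|\geq1$ on $Q$ and spectrum in $B_{e^t}$. The function $\psi_Qf$ has spectrum in $e^LE_-(2e^{t-L})$, so
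\[\|1_{E_+(h)}f\|^2\leq C\rho_{[t,L]}^2\int w|f|^2,\qquad w:=\sum_Q|\psi_Q|^2.\]
Write $f=\sum f_J$ by cutting the spectrum into cubes $J$ of side $e^t$. Since $w\geq0$ has spectrum in $B_{2e^t}$, we have $\int w|f|^2\leq C\sum_J\int w|f_J|^2$. Finally $w$ is bounded by a summable combination of translates of the indicator function of $E_+(e^{-t})$. Hence $\int w|f_J|^2\leq C\rho_{[0,t]}^2\|f_J\|^2$.
\qed

\subsection{A uniqueness lemma}
The next lemma is a version, along a sequence of scales, of the ``watermelon'' theorem of Kashiwara. The proof adapts the classical one, see \cite[Sec. 9.6]{Ho} and \cite{Sj}.

\begin{lem}\label{melon}
Let $f\in\mc S'(\rr^n)$ vanish on a ball. If $\supp\hat f$ is $\nu$-line porous at $(\xi_0,R_j)$ for some $\xi_0$ and some sequence $R_j\to\infty$, then $f=0$.
\end{lem}
\textsl{Proof}: we may take $\xi_0=0$. Suppose $f\neq0$, and enlarge the ball until it touches $\supp f$ at a point $y_0$. There is then a unit vector $v$ with $\dist(y_0+tv,\supp f)=t$ for $0\leq t\leq t_0$. Along a subsequence, there is $a\in\rr$ such that $\hat f$ vanishes on $B(-R_jav,\nu R_j/2)$. For $z\in\cc^n$ let
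\[F_R(z):=\Big(\frac R{2\pi}\Big)^{\frac n2}\int e^{-R(z-y)^2/2}f(y)\,dy=c_n\int e^{iz\cdot\xi-|\xi|^2/2R}\hat f(\xi)\,d\xi.\]
Let $U$ be the upper regularization of $\limsup_j R_j^{-1}\log|F_{R_j}|$. It is plurisubharmonic or $-\infty$. The first formula gives $2U(z)\leq|\Im z|^2-\dist(\Re z,\supp f)^2$. The second gives $2U(z)\leq|\Im z|^2-c$ when $\Im z$ is near $av$.

Thus the subharmonic function $w(\zeta):=U(y_0+\zeta v)+\frac12\Re(\zeta^2)$ satisfies
\[w(\zeta)\leq\tfrac12\min(\Re\zeta,0)^2\quad\textrm{ for }\Re\zeta\leq t_0,\]
and it is negative near $ia$. By the maximum principle and Hopf's lemma in the strip $0<\Re\zeta<t_0$, we get $w(\zeta)\leq-c\,\Re\zeta$ for small $\zeta$ in this strip. The mean of $w$ on the circle $|\zeta|=r$ is then at most $-c'r+r^2$, so $U(y_0)=w(0)<0$. By Hartogs' lemma $F_{R_j}\to0$ uniformly near $y_0$. Since $F_R\to f$ on $\rr^n$, this contradicts $y_0\in\supp f$.
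\qed

\subsection{Proof of Theorem \ref{fup}}
As in \cite{BD}, we prove an estimate at one scale and iterate it. We may assume that $L$ is an integer. Put $\eps=\eta/10$ and $\Xi=e^LE_+$. We must bound $\|1_{E_-(h)}f\|$ when $f$ has spectrum in $\Xi(1)$.

Let $N$ be a large integer. Call $j\in[0,L)$ \emph{good} for $\xi\in\Xi$ if, for each $1\leq i\leq N$, the set $\Xi$ is $\nu$-line porous at $(\xi,e^l)$ for at least $\eps i$ of the integers $l\in[j,j+i)$. The other $j$ can be covered by disjoint intervals in which the line porous scales have density less than $\eps$. Hence each $\xi\in\Xi$ has at least $(p-\eps)L-N-1$ good integers.

Let $Y_j$ be the $Re^{-j}$-neighbourhood of the set of $y\in E_-$ such that $E_-$ is $\nu$-porous at $(y,e^{-j})$. Let $\Xi_j$ be the $Re^j$-neighbourhood of the set of $\xi$ for which $j$ is good. Here $R$ is chosen so that $\mathsf g=\pi^{-n/2}e^{-|z|^2}$ has mass at least $1-\eps$ in $B_{R-1}$.\\

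\emph{One scale.} Fix $j$ and dilate so that $e^j$ becomes $1$. Let
\[Vf(y,\xi)=c_n\int e^{-|z-y|^2/2-iz\cdot\xi}f(z)\,dz\]
be normalized as an isometry. Let $d_-=\min(1,2\dist(\cdot,E_-)/\nu)$ and define $d_+$ in the same way from $\Xi$. Let $w$ be the probability density proportional to $\cjg\cdot\cjd^{-2n-1}$ on $\rr^{2n}$. We claim that for $N,M$ large, depending only on $n,\nu,\eps$,
\begin{equation}\label{local}
|Vf|^2\leq w*\Big(\eps|Vf|^2+M|V(d_-f)|^2+M|V(d_+(D)f)|^2\Big)\quad\textrm{ on }Y_j\times\Xi_j.
\end{equation}
Otherwise there are counterexamples $f_k$ with $N,M\to\infty$. After translation and modulation, the inequality fails at the origin, and we normalize $\int w|Vf_k|^2=1$. Since $\cjg f,\varphi\cjd=\cjg Vf,V\varphi\cjd$, the sequence is bounded in $\mc S'$. A subsequence converges to some $f$ with $|Vf(0)|^2\geq\eps$, while $d_-f_k$ and $d_+(D)f_k$ tend to $0$ in $\mc S'$.

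Now $d_\pm=1$ on the ball of half radius inside each hole. So $f$ vanishes on a ball. By a diagonal extraction, the sets of line porous scales converge to a set of lower density at least $\eps$, and $\supp\hat f$ is $\nu/4$-line porous at a fixed point at all these scales. This contradicts Lemma \ref{melon} and proves \eqref{local}.

Define $\phi_j=1_{Y_j}*\mathsf g-Md_-^2$ and $\psi_j=1_{\Xi_j}*\mathsf g-Md_+^2$. The marginals of $|Vf|^2$ are $|f|^2*\mathsf g$ and $|\hat f|^2*\mathsf g$, and $1_{Y_j}(y)+1_{\Xi_j}(\xi)\leq1+1_{Y_j\times\Xi_j}$. Integrating \eqref{local} therefore gives $\phi_j+\psi_j(D)\leq1+\eps$ as operators. The function $\psi_j$ is bounded and Lipschitz. By a convolution which changes it by at most $\eps$, we arrange that its Fourier transform is supported in a fixed ball. Undoing the dilation, we have uniformly bounded functions with
\begin{equation}\label{additive}
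\phi_j+\psi_j(D)\leq1+2\eps,\qquad|\nabla\phi_j|\leq Ce^j,
\end{equation}
and the kernel of $\psi_j(D)$ is supported within distance $Ce^{-j}$ of the diagonal.\\

\emph{Iteration.} Set $A_j=\sum_{0\leq i<j}\phi_i$ and $A'_j=\sum_{j\leq i<L}\psi_i$. Since $|\nabla A_j|\leq Ce^j$, a decomposition into cubes of side $e^{-j}$ shows that $e^{zA_j}\psi_j(D)e^{-zA_j}$ is uniformly bounded for complex $|z|\leq1$. By Cauchy's formula it equals $\psi_j(D)+O(|z|)$. For small $\kappa>0$ let $e_j=\|e^{\kappa A_j}e^{-\kappa A'_j(D)}f\|$. Then \eqref{additive} gives
\[e_{j+1}\leq\big\|e^{\kappa\phi_j}\,e^{\kappa A_j}e^{\kappa\psi_j(D)}e^{-\kappa A_j}\big\|\,e_j\leq\big(1+\kappa(1+2\eps)+C\kappa^2\big)e_j.\]
On $E_-(h)$ and on $\Xi(1)$, the terms $Md_\pm^2$ have a bounded sum over $j$. Hence $A_L\geq(q-\eps)L-C$ on $E_-(h)$ and $A_0'\geq(p-3\eps)L-C$ on $\Xi(1)$. Comparing $e_L$ with $e_0$, we find
\[\|1_{E_-(h)}f\|\leq C\exp\big(\kappa L(1+6\eps+C\kappa-p-q)\big)\|f\|,\]
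and it remains to choose $\kappa$ small.
\qed

\subsection{Spheres}
Let $n\geq2$ and $n/2<\alpha<n$. Let $\mu\geq0$ be a measure on $B_1$ with $\mu(B(y,r))\leq Kr^\alpha$ for all $y,r$. Then for $R\geq1$ and $\eps>0$,
\begin{equation}\label{duzhang}
\int_{S^{n-1}}|\hat\mu(R\omega)|^2d\omega\leq C_\eps K\mu(B_1)R^{-\alpha(n-1)/n+\eps}.
\end{equation}
This is due to Wolff \cite{W} for $n=2$ and to Du-Zhang \cite{DuZ} for $n\geq3$.

\begin{lem}\label{sphere}
Let $S$ be a sphere of radius comparable to $1$, and $h=e^{-L}$. Let $E$ lie in a unit ball, and assume that for $h\leq r\leq1$ each $E\cap B(y,r)$ can be covered by $K(r/h)^\alpha$ balls of radius $h$. Then $\rho_L(S,E)\leq CK^{1/2}h^{(n-\alpha)/3n}$.
\end{lem}
\textsl{Proof}: let $\mu=h^{\alpha-n}1_{E(h)}dy$ and $u(y)=\int_Se^{ix\cdot y/h}\varphi(x)dx$, where $\|\varphi\|_{L^2(S)}=1$. Apply \eqref{duzhang} to the restrictions of $\mu$ to the sets where $\pm\Re u$ or $\pm\Im u$ exceeds $s$. By Cauchy-Schwarz on $S$ this gives $s^2\mu(|u|>s)\leq C_\eps Kh^{\alpha(n-1)/n-\eps}$. As $u$ is bounded, the same bound holds for $\int|u|^2d\mu$, with $2\eps$ in place of $\eps$. Foliating $S(h)$ by spheres, we get $\rho_L^2\leq C_\eps Kh^{1-n}h^{n-\alpha}h^{\alpha(n-1)/n-2\eps}=C_\eps Kh^{1-\alpha/n-2\eps}$.
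\qed

\section{Limit sets}

\subsection{Cusps and geodesic planes}
For elementary groups, Theorem \ref{main} follows by summing the resolvent of $\hh^{n+1}$ over the group, or by separation of variables for a cusp of maximal rank. We therefore assume that $\Gamma$ is non-elementary. We write points of $\hh^{n+1}$ as $(z,r)\in\rr^n\times(0,\infty)$, and $G$ is the full isometry group.

Let $\mc C$ be a large fixed neighbourhood of the convex hull of $\Lambda$. There is an invariant family of disjoint horoballs, based at the parabolic points, whose complement in $\mc C$ is compact modulo $\Gamma$ \cite{Bo}. The \emph{depth} $b(m)$ of a point is its distance to the complement of the horoballs. For a fixed point $o$ and $m\in\mc C$, we have $d(m,\Gamma o)\leq b(m)+C$. A ball of bounded radius meets boundedly many horoballs.

A \emph{cusp chart} is a half-space model in which a given horoball is $\{r>1\}$. The stabilizer $\Gamma_\infty$ then acts co-compactly on an affine subspace whose dimension $k$ is the rank, and $\Lambda\setminus\{\infty\}$ lies at bounded distance from this subspace. If $k=n$, then $\Lambda$ is invariant under a lattice of translations.

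In a horoball with base point $p\in\rr^n$ and Euclidean diameter $D$,
\begin{equation}\label{depth}
b(z,r)=\log\frac{Dr}{|z-p|^2+r^2}.
\end{equation}
A \emph{rise} of a unit speed geodesic is a maximal interval on which it lies in a horoball and its depth increases. A rise begins at depth $0$, and if it is finite it is followed by a descent of the same length. Up to a bounded error, the depth has slope $\pm1$ on these two intervals. On a vertical geodesic, the top of the rise is at $r=|z-p|$.

The box dimension of $\Lambda$ is $\delta$ \cite{SU}, and $\delta<n$ since the volume is infinite \cite{Su,Tu}. Fix $\alpha$ with $\max(\delta,n/2)<\alpha<n$. The visual metrics seen from two points at distance $d$ are $e^d$-bilipschitz. It follows that if $g\in G$ and $g(z,r)\in\mc C$ has depth $b$, then for $r'\leq r$
\begin{equation}\label{count}
g^{-1}\Lambda\cap B(z,Cr)\textrm{ is covered by }C'e^{nb}(r/r')^\alpha\textrm{ balls of radius }r'.
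\end{equation}

Lee-Oh \cite{LO} prove that the convex core of a geometrically finite manifold of infinite volume contains only finitely many maximal totally geodesic submanifolds of dimension at least two, and that these are properly immersed. (If $\Gamma$ preserves a proper subspace, we apply this in the smallest one, unless $\Gamma$ is a lattice there, in which case the conclusion is trivial.) Thus there is a locally finite $\Gamma$-invariant family $\mc S$ of proper totally geodesic subspaces of the convex hull, such that each $2$-plane of the hull lies in one of them. For $n=1$ this family is empty.

A \emph{stay} of a geodesic is a maximal interval on which it is within distance $1$ of a given $\Sigma\in\mc S$. If $m\in\mc C$, then
\begin{equation}\label{planes}
\#\{\Sigma\in\mc S:\ d(m,\Sigma)\leq C\}\leq C'e^{nb(m)}.
\end{equation}
Indeed each such $\Sigma$ leaves the horoballs within distance $b(m)+C$ of $m$. It thus passes near one of the $O(e^{nb(m)})$ points of $\Gamma o$ within about that distance.

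\begin{lem}\label{porous}
Given $H$ and $L_0$, there is $\nu>0$ such that the following holds whenever $g(z,r)\in\mc C$ has depth at most $H$. The set $g^{-1}\Lambda$ is $\nu$-porous at $(z,r)$. Moreover, either it is $\nu$-line porous there, or $[-L_0,L_0]$ is contained in a stay of $t\mapsto g(z,re^t)$.
\end{lem}
\textsl{Proof}: we may take $(z,r)=(0,1)$ and $g$ in a compact set. The first claim holds because $\Lambda$ is closed and nowhere dense. Suppose line porosity fails for $g_i\to g$ and $\nu_i\to0$. Then $g^{-1}\Lambda$ contains a line through $0$, so the geodesic $g(0,e^t)$ lies in some $\Sigma\in\mc S$. For large $i$, the geodesic $g_i(0,e^t)$ is close to $\Sigma$ on $[-L_0,L_0]$.
\qed

\subsection{Three estimates on an interval of scales}\label{blocks}
Let $g_\pm\in G$ and $h=e^{-L}$, and let $E_\pm\subset B_3$ lie within distance $2h$ of $g_\pm^{-1}\Lambda$. To $x\in E_+$ and $y\in E_-$ we attach the geodesics
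\[c^+_x(t)=g_+(x,e^{-t}),\qquad c^-_y(t)=g_-(y,e^{t-L}),\]
and we assume that they lie in $\mc C$ for $0\leq t\leq L$. We call $(E_+,E_-)$ a \emph{pair of length $L$}. The intervals $I,J$ below are contained in $[0,L]$, and the constants do not depend on the pair.

The first estimate says that a rise of $c^+$ has to be matched by a rise of $c^-$.

\begin{lem}\label{match}
Let $I=[t_1,t_1+\ell]$ and $0<\eps<1/4$. Suppose that $I$ is contained in a rise of each $c_x^+$, and that $[t_1+\eps\ell,t_1+(1-\eps)\ell]$ is not contained in a rise of any $c^-_y$. Then $\rho_I\leq Ce^{-c\eps\ell}$.
\end{lem}
\textsl{Proof}: in a rescaled piece of $E_+$ only boundedly many horoballs occur. By \eqref{depth}, each point is within $e^{-\ell}$ of one of their base points. By \eqref{hs}, it suffices to show that $|E(e^{-\ell})|\leq Ce^{-c\eps\ell}$ for each rescaled piece $E$ of $E_-$.

In the rescaled chart, $c_y^-(t_1+\ell-t)=(y,e^{-t})$. Consider first the $y$ for which this point has depth at most $1$ at some integer $t=j\in[0,(1-\eps)\ell]$. Applying \eqref{count} in balls of radius $e^{-j}$, we see that they contribute at most $\sum_jCe^{-(n-\alpha)(\ell-j)}\leq Ce^{-(n-\alpha)\eps\ell}$. For the other $y$, the point remains for $0\leq t\leq(1-\eps)\ell$ in a single horoball, taken among boundedly many. The hypothesis and \eqref{depth} then force $|y-p|\leq e^{-\eps\ell}$, where $p$ is its base point.
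\qed

The second estimate says that two rises cannot be matched too well. Put $\theta=1/(10n)$.

\begin{lem}\label{comb}
Let $J=[t_1-\theta\ell,t_1+\ell]$. Suppose that each $c_x^+$ has a rise which begins at $t_1+O(1)$ and lasts at least until $t_1+\ell-O(1)$. Suppose that each $c^-_y$ has a rise $[t_1',t_2']$ with
\[|t_1'-t_1|\leq\theta\ell/2,\qquad t_1+\ell\leq t_2'\leq t_1+3\ell/2.\]
Then $\rho_J\leq Ce^{-c\ell}$.
\end{lem}
\textsl{Proof}: we work with rescaled pieces, at resolution $1/R$ with $R=e^{(1+\theta)\ell}$. The piece of $E_+$ lies within $C/R$ of a set $\mc Q$ of base points of horoballs, whose diameters are comparable to $e^{-\theta\ell}$. The horoballs are disjoint, so $\#\mc Q\leq Ce^{n\theta\ell}$, and $R|q-q'|\geq ce^\ell$ for distinct $q,q'\in\mc Q$.

In the piece $E$ of $E_-$ we may assume that only one horoball occurs, with base point $p$ and diameter $D$. By \eqref{depth}, $|y-p|$ is comparable on $E$ to some $P\in[1,e^{\ell/2}]$. Also $\varrho:=P^2/D$ lies, up to constants, between $e^{-(1+\theta/2)\ell}$ and $e^{-(1-\theta/2)\ell}$. The map to the cusp chart is
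\[w(y)=w_0+D\,O\frac{y-p}{|y-p|^2},\qquad O\in O(n),\]
and its derivative has size $1/\varrho$ near $E$. If the rank is less than $n$, then $E$ lies within $C\varrho$ of a sphere or a hyperplane. In this case \eqref{hs} gives $\rho_J^2\leq Ce^{n\theta\ell}\varrho$, which suffices.

Assume that the rank is $n$, and put $\eps_0=e^{-\theta\ell/2}$. Then $w$ maps $E(1/R)$ into $\Lambda(C\eps_0)$. By \eqref{count}, the indicator function of the latter set has a smooth periodic majorant $\omega=\sum_k\omega_ke^{ik\cdot w}$ with
\[\omega_0\leq C\eps_0^{n-\alpha},\qquad\sum_k|\omega_k|\leq C\eps_0^{-n}.\]
Cover $E(1/R)$ by boundedly many small balls, and let $\chi\geq0$ be a bump function adapted to one of them. For $k\neq0$, the Hessian of $k\cdot y/|y|^2$ vanishes nowhere. So there is a unit vector $v$ with $|\partial_v^2(k\cdot w)|\geq c/(\varrho P)$ on $\supp\chi$. Van der Corput's lemma gives, uniformly in $\xi$,
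\[\Big|\int\chi(y)e^{i\xi\cdot y+ik\cdot w(y)}dy\Big|\leq C(\varrho P)^{1/2}\leq Ce^{-\ell/5}.\]
The last bound also holds for $k=0$ if $|\xi|\geq ce^\ell$. By Schur's test,
\[\int\chi(y)\,\omega(w(y))\Big|\sum_{q\in\mc Q}a_qe^{iRq\cdot y}\Big|^2dy\leq C\big(\eps_0^{n-\alpha}+e^{n\theta\ell}\eps_0^{-n}e^{-\ell/5}\big)\sum_q|a_q|^2.\]
The bracket is $O(e^{-c\ell})$. For a function $F$ supported in $\mc Q(C/R)$, we apply this with $a_q=F(q+z)$, then integrate over $|z|\leq C/R$ using Cauchy-Schwarz.
\qed

The third estimate concerns the beginning of a stay. Put $\eta_0=(n-\alpha)/(12n^2)$.

\begin{lem}\label{stay}
Let $I=[t_1,t_1+\ell]$. Suppose that each $c_x^+$ has a stay which begins at $t_1+O(1)$ and lasts at least until $t_1+\ell-O(1)$. Suppose that all $c_x^+$ and $c_y^-$ have depth at most $\eta_0\ell$ on $I$. Then $\rho_I\leq Ce^{-c\ell}$.
\end{lem}
\textsl{Proof}: we may assume $\ell$ large. By \eqref{planes}, at most $Ce^{n\eta_0\ell}$ subspaces $\Sigma$ occur in a rescaled piece of $E_+$. In the rescaled chart, $\partial\Sigma$ has radius at least $c$ and passes within $Ce^{-\ell}$ of the corresponding points $x$. Its radius is at most $C$, since otherwise the distance from $c_x^+$ to $\Sigma$ at the beginning of the stay would be less than $1$. We enlarge $\partial\Sigma$ to a hypersphere of the same radius and use Lemma \ref{sphere}, with $K=Ce^{n\eta_0\ell}$ by \eqref{count}. This gives $\rho_I\leq Ce^{2n\eta_0\ell-(n-\alpha)\ell/3n}$.
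\qed

\section{The spectral gap}

The resonances form a discrete set, symmetric about the real axis, and those with $\Re(\la)>n/2$ lie in $(n/2,n]$. If Theorem \ref{main} fails, there is therefore a sequence of resonances
\[\la=\sigma+iT/2,\qquad\sigma\to n/2,\qquad T\to+\infty.\]
We fix such a sequence, omit its index, and put $\tau=\log T$.

\subsection{Resonant states}\label{states}
For $\psi\in C_0^\infty(X)$, the function $r^{-\la}R(\la)\psi$ is smooth up to the regular part of the boundary, meromorphically in $\la$ \cite{GM}. Choose $\psi$ such that $R(\cdot)\psi$ has a pole at our resonance, and let $u\neq0$ be the leading Laurent coefficient. It is an eigenfunction, which we lift to $\hh^{n+1}$.

We need its behaviour in a cusp chart. If the rank is $n$, analytic continuation of each Fourier mode shows that $u$ is a multiple of $r^{n-\la}$ plus a rapidly decreasing function. If the rank is $k<n$, let $\chi$ be a cutoff to a cusp neighbourhood disjoint from $\supp\psi$, smooth in $(z,r^2)$. For $\Re(\la)>n$,
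\[\chi R(\la)\psi=R_\infty(\la)[\Delta,\chi]R(\la)\psi,\]
where $R_\infty$ is the sum over $\Gamma_\infty$ of the resolvent of $\hh^{n+1}$. The commutator term is $O(r^{\sigma+2})$ and has bounded support modulo $\Gamma_\infty$. So the integral and the sum converge for $\sigma>(n-1)/2$, and the identity persists there. Consequently $u$ grows at most exponentially on $\hh^{n+1}$, at a rate independent of $T$, and for fixed $z$ in a cusp chart
\begin{equation}\label{outgoing}
u(z,r)=O(r^{k-\sigma})\ \textrm{ if }k<n,\qquad u(z,r)=c\,r^{n-\la}+O(r^{-\infty})\ \textrm{ if }k=n.
\end{equation}

An eigenfunction of exponential growth is the Poisson transform of a unique distribution $f$ on the sphere \cite{vdBS}. In the chart given by $g\in G$, it is a distribution $f_g$ such that $u(g(z,r))$ is the pairing of $f_g$ with $(r/(r^2+|z-\cdot|^2))^\la$. We have $f_{\gamma g}=f_g$ for $\gamma\in\Gamma$, and
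\begin{equation}\label{change}
\cjg f_{gk},\varphi\cjd=\cjg f_g,|(k^{-1})'|^\la\,\varphi\circ k^{-1}\cjd,\qquad k\in G.
\end{equation}
For $\varphi\in C_0^\infty(\rr^n)$, the number $\cjg f_g,\varphi\cjd$ is a nonzero multiple of the coefficient of $r^{n-\la}$ in the expansion of $\int u(g(z,r))\varphi(z)dz$ as $r\to0$. Hence $f$ is supported in $\Lambda$. This expansion is obtained by iterating the equation $(r\partial_r-\la)(r\partial_r-n+\la)u=-r^2\sum\partial_{z_i}^2u$, and the number of iterations depends only on the growth rate of $u$. So the order of $f$ is bounded independently of $T$. We fix a large even integer $N$ and set
\[m(g):=\sup\big\{|\cjg f_g,\varphi\cjd|:\ \varphi\in C_0^\infty(B_1),\ \|\varphi\|_{H^N}\leq1\big\}.\]
This is a locally bounded function on $\Gamma\backslash G$.

\subsection{A transfer inequality}
Let $a_t(z)=e^tz$, $n_y(z)=z+y$, $\iota(z)=z/|z|^2$ and $\bar n_x=\iota n_x\iota$. The \emph{segment} of $g$ is the curve $g(0,e^t)$, $0\leq t\leq\tau$. We write $b(g)$ for the depth of its initial point. For $10\leq L\leq\tau/2$ put $h=e^{-L}$, $\eps=e^L/T$, and
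\[g_x^+=g\bar n_{\eps x}\quad(x\in B_1),\qquad g_y^-=gn_ya_{-L}\quad(y\in B_3).\]
We call $g_y^-$ a \emph{predecessor} of $g_x^+$. The segment of $g_y^-$ with its first $L$ units removed is at bounded distance from the segment of $g_x^+$ with its last $L$ units removed. The removed parts are the curves $c_y^-$ and $c_x^+$ of Subsection \ref{blocks}, for $g_-=g$ and $g_+=ga_{\tau-L}\iota$.

\begin{lem}\label{transfer}
Let $E_+\subset B_1$, and let $(E_j)$ be a finite partition of the set $\{y\in B_3:\ m(g_y^-)\neq0\}$. Then
\[\Big(\int_{E_+}m(g_x^+)^2dx\Big)^{\frac12}\leq Ch^{\sigma-\frac n2}\sum_j\rho_L(E_+,E_j)\Big(\int_{E_j}m(g_y^-)^2dy\Big)^{\frac12}.\]
\end{lem}
\textsl{Proof}: for $k=\bar n_{\eps x}$, the weight in \eqref{change} is $(1-2\eps x\cdot z+\eps^2|x|^2|z|^2)^{-\la}$. Since $T\eps^2\leq1$, it equals $e^{ix\cdot z/h}$ times a function with uniformly bounded derivatives on $B_2$. Take $\chi\in C_0^\infty(B_{5/2})$ equal to $1$ on $B_2$, and put $F=\chi f_g$. With the convention $\hat F(\xi)=\cjg F,e^{i\xi\cdot z}\cjd$, we get
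\begin{equation}\label{front}
\int_{E_+}m(g_x^+)^2dx\leq C\int W|\hat F|^2d\xi,\qquad W(\xi):=\int_{E_+}\cjg\xi-x/h\cjd^{-2N}dx.
\end{equation}
Let $\vartheta\geq0$ be smooth, supported in $B_{1/4}$ and of integral $1$, and let $\vartheta_h=h^{-n}\vartheta(\cdot/h)$. Then $F=\sum F_j$ with $F_j=(1_{E_j}*\vartheta_h)F$. By \eqref{change},
\[|\cjg F_j,\psi\cjd|\leq Ch^{\sigma-n}\int_{E_j}m(g_y^-)\,\|\psi(y+h\,\cdot)\|_{H^N(B_1)}dy.\]
By Cauchy-Schwarz and duality,
\[Q_j:=\int\cjg h\xi\cjd^{-2N}|\hat F_j|^2d\xi\leq Ch^{2\sigma-2n}\int_{E_j}m(g_y^-)^2dy.\]
For $|\xi|\leq2/h$ we have $|\hat F_j|\leq2|\widehat{F_j*\vartheta_h}|$. The function $F_j*\vartheta_h$ is supported in $E_j(h)$ and its squared $L^2$ norm is $O(Q_j)$. Also $h^{-n}W$ is an integrable combination of translates of $1_{E_+/h}$. So this region contributes at most $Ch^n\rho_L(E_+,E_j)^2Q_j$ to $\int W|\hat F_j|^2$. The region $|\xi|\geq2/h$ contributes at most $Ch^{2N}Q_j$. This is absorbed in the previous bound, because $\rho_L^2\geq ch^n$ for nonempty sets. We conclude by \eqref{front} and the triangle inequality.
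\qed

\subsection{Heavy sets}
Call $g$ \emph{trapped} if $g^{-1}\Lambda$ meets both $\{|z|\leq1\}$ and $\{|z|\geq T/2\}\cup\{\infty\}$. Its segment then lies in $\mc C$. If $g_x^+$ is trapped, $g^{-1}\Lambda$ contains a point $z$ with $1/|z|\leq\eps(1+2h)$. It follows that every predecessor $g^-_y$ with $m(g_y^-)\neq0$ is trapped. For a large constant $A$ we set
\[\mc A:=\{g\in\Gamma\backslash G\textrm{ trapped},\ b(g)\leq A\tau\},\qquad\mc M(\mc B):=\int_{\mc B}m(g)^2dg.\]
The set $\mc A$ is relatively compact, so $\mc M(\mc A)<\infty$. Moreover $\mc M(\mc A)>0$, since the sphere is covered by finitely many sets $gB_{1/2}$ with $g\infty\in\Lambda$. The next lemma says that nothing comes down from the top of the cusps. It is proved in the Appendix.

\begin{lem}\label{high}
If $A$ and $N$ are large enough, the trapped predecessors of elements of $\mc A$ which are not in $\mc A$ have mass $O(T^{-1})\mc M(\mc A)$.
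\end{lem}

From now on, sets depend on the index of the sequence, and limits are taken along a fixed non-principal ultrafilter. We call $\mc B\subset\mc A$ \emph{heavy} if $\mc M(\mc B)\geq T^{-o(1)}\mc M(\mc A)$, and \emph{light} otherwise. A finite union of light sets is light. If a heavy set is cut into $T^{o(1)}$ pieces, one of them is heavy.

\begin{prop}\label{step}
Let $\mc B$ be heavy, let $10\leq L\leq\tau/2$, and let $\mc A$ be partitioned into $T^{o(1)}$ classes. There is a heavy set $\mc B'$, contained in one class and made of predecessors of elements of $\mc B$, and there is $g\in G$, such that
\[E_+=\{x\in B_1:\ g_x^+\in\mc B\},\qquad E_-=\{y\in B_3:\ g_y^-\in\mc B'\}\]
form a pair of length $L$ with
\begin{equation}\label{noloss}
\rho_L(E_+,E_-)\geq T^{-o(1)}.
\end{equation}
\end{prop}
\textsl{Proof}: split the predecessors of elements of $\mc B$ on which $m\neq0$ into sets $\mc B_j$, according to their class. We use one more set for those outside $\mc A$. Let $\rho_j$ be the supremum over $g$ of the corresponding $\rho_L$. Take the $L^2(\Gamma\backslash G)$ norm in Lemma \ref{transfer}. By right invariance of the Haar measure,
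\[\mc M(\mc B)^{1/2}\leq T^{o(1)}\sum_j\rho_j\,\mc M(\mc B_j)^{1/2}.\]
The term outside $\mc A$ is negligible by Lemma \ref{high}. The largest remaining term gives $\mc B'$.
\qed

We say that $\mc B'$ is obtained by \emph{a step of length $L$}. By making a light set one of the classes, we can always avoid it. During consecutive steps we keep a single time axis, so that a step moves the segments from $[0,\tau]$ to $[-L,\tau-L]$. The interval $[\tau-L,\tau]$ is the \emph{window} of the step. The lemmas of Subsection \ref{blocks} compare a time $t$ of the window with the time $t-\tau$. On the common part of the two segments, long rises and long stays agree up to a bounded error at their ends. We only ever make a bounded number of steps.

\subsection{The time spent in the cusps}

\begin{prop}\label{cusps}
For each $\eta>0$ there is $H$ such that the set of $g\in\mc A$ whose segment spends a time at least $\eta\tau$ at depth larger than $H$ is light.
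\end{prop}
\textsl{Proof}: intersect the rises of the geodesic of $g$ with $[0,\tau]$, and let $\mc U_H(g)$ be the union of the resulting intervals of length at least $H$. Put
\[u_*:=\inf_H\ \sup\big\{s\geq0:\ \{g\in\mc A:\ |\mc U_H(g)|\geq s\tau\}\textrm{ is heavy}\big\},\]
where the infimum is over constants $H$.

It suffices to show $u_*=0$. Indeed, the time spent at depth larger than $H$ is at most $2|\mc U_H(g)|+b(g)+2H+C$, so we then only need $\{b(g)\geq\eta\tau\}$ to be light for small $\eta$. If it were heavy, we could make steps of length $\tau/2$ avoiding the light set $\{|\mc U_H|\geq\eta\tau/4\}$. Each would increase $b$ by at least $\tau/4$, contradicting $b\leq A\tau$.

Suppose then that $u_*>0$. The \emph{pattern} of $g$ is $\mc U_H(g)$ with its endpoints rounded inwards to integers. If $H\to\infty$ there are only $T^{o(1)}$ patterns. Call a heavy set \emph{extremal} if its elements have a common pattern $\mc U$, for some $H\to\infty$ with $H=o(\tau)$, and $|\mc U|=u_*\tau+o(\tau)$. Extremal sets exist by a diagonal argument. By the definition of $u_*$, a common pattern of a heavy set with $H\to\infty$ cannot have larger measure.\\

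\emph{The pattern is periodic.} Make a step from an extremal set, with window $W$, the classes being the patterns for $H/2$. Let $\mc U'$ be the new pattern, and fix a small $\eps>0$. A \emph{partner} of a component $I$ of $\mc U\cap W$ is a component of $\mc U'$ which contains $I-\tau$, apart from a length $\eps|I|$ at each end. Lemmas \ref{product} and \ref{match}, together with \eqref{noloss}, show that
\begin{equation}\label{partner}
\textrm{the components without a partner have total length }o(\tau).
\end{equation}
Since $\eps$ is arbitrary, $|\mc U'|\geq|\mc U|-o(\tau)$. The new set is therefore extremal, and
\begin{equation}\label{periodic}
\mc U'\cap(W-\tau)\textrm{ and }(\mc U\cap W)-\tau\textrm{ differ by a set of measure }o(\tau).
\end{equation}
Both statements remain true at each of the following steps, whatever their lengths.

Partners are also not much longer than the rises they match. Let $I=[t_1,t_2]$ be a rise. The interval $[t_2,t_2+\eps|I|]$ is part of a descent. At least half of $[t_1-\eps|I|,t_1]$ lies outside the rises, because each rise there is followed by its descent before $t_1$. Say that $I$ is \emph{overshot} if its partner contains the translate by $-\tau$ of one of these two intervals. This produces a length $\eps|I|/2$ of the difference in \eqref{periodic}, next to $I-\tau$. By Vitali's lemma,
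\begin{equation}\label{overshot}
\textrm{the overshot rises have total length }o(\tau),
\end{equation}
as long as the intervals involved lie in windows of the steps that have been made.

To $I$ we associate $\ell=\frac45|I|$ and $J(I)=[t_1-\theta\ell,t_1+\ell]$. Suppose that $J(I)$ lies in one window and that $I$ has a partner and is not overshot. For $\eps$ small, Lemma \ref{comb} then applies on $J(I)$. We distinguish two cases.\\

\emph{First case: in every extremal pattern, all components have length $o(\tau)$.} After at most one step, we may assume that $\mc U$ has measure at least $u_*\tau/3$ in $[\tau/2,\tau]$. Make a step with this window. By \eqref{partner} and \eqref{overshot}, Lemma \ref{comb} applies to all components in the window, except some of total length $o(\tau)$. By Vitali's lemma we can select disjoint intervals $J(I)$ of total length at least $c\tau$. There are $o(\tau)$ of them, so Lemma \ref{product} gives $\rho_L\leq T^{-c}$. This contradicts \eqref{noloss}.\\

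\emph{Second case: some extremal pattern has a component of length at least $a\tau$,} with $0<a<1/4$ fixed. Make steps of length $\tau/4$. The depth is $O(\tau)$, so after boundedly many steps the beginning $t_1$ of this rise has appeared. Continue until the segments first start before $t_1-\frac98\tau$.

Apply \eqref{partner} to the parts of $[t_1,t_1+a\tau]$ lying in the successive windows. It shows that the depth increases by $a\tau-o(\tau)$ on $[t_1-\tau,t_1-\tau+a\tau]$. Up to $o(\tau)$, this interval thus lies in a single rise $I_1$. By \eqref{periodic}, applied just before $t_1$ as in the proof of \eqref{overshot}, $I_1$ begins at $t_1-\tau+o(\tau)$. Its descent ends before $t_1+O(1)$, so
\[a\tau-o(\tau)\leq|I_1|\leq\tau/2+o(\tau).\]
In particular $|J(I_1)|<\tau/2$, and the windows used so far lie after $I_1$. We can therefore choose the next steps so that $J(I_1)$ is one of the windows. The argument just given, applied at both ends of $I_1$, shows that the segments obtained at that step contain a rise equal to $I_1-\tau$ up to $o(\tau)$. Lemma \ref{comb} again contradicts \eqref{noloss}. Hence $u_*=0$.
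\qed

Since the depth is $1$-Lipschitz, we deduce that for every $\eta>0$
\begin{equation}\label{low}
\textrm{the set of }g\in\mc A\textrm{ whose segment reaches depth }\eta\tau\textrm{ is light.}
\end{equation}

\subsection{Long stays}

\begin{prop}\label{longstay}
For $0<\eta<1/4$, the set of $g\in\mc A$ with a stay meeting $[0,\tau]$ in a length at least $\eta\tau$ is light.
\end{prop}
\textsl{Proof}: let $C_0$ be a large constant. Let $\mc N_\eta$ be the set of $g\in\mc A$ having such a stay which begins at a time $t_1\geq C_0$. If $\mc N_\eta$ is heavy, we may fix $t_1$ up to a bounded error. We then make steps so that $[t_1,t_1+\eta\tau]$ becomes a window, up to a bounded error. By \eqref{low} we may keep the depth below $\eta_0\eta\tau/2$. Lemma \ref{stay} then contradicts \eqref{noloss}. So all the sets $\mc N_\eta$ are light.

Suppose now that the set in the statement is heavy. Remove $\mc N_{\eta/2}$ from it, and make steps of length $\tau/2$ avoiding $\mc N_{\eta/2}$. After each step, the stay must begin less than $C_0$ after the start of the segment. After two steps, each segment is thus within bounded distance of a single $\Sigma\in\mc S$.

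Consider the pair $(E_+,E_-)$ given by a third step, for which $h=T^{-1/2}$. By \eqref{low} and \eqref{planes}, we may assume that at most $h^{-1/4}$ subspaces $\Sigma$ occur for $x\in E_+$. Fix one of them. The segment of each $g_y^-$, $y\in E_-$, follows $\Sigma$ on its second half. As it avoids $\mc N_{\eta/2}$, it follows $\Sigma$ throughout. In the chart $g$, take a hyperplane containing $\Sigma$, with equation
\[P(z,r):=a(|z|^2+r^2)+v\cdot z+d=0,\qquad|v|^2-4ad=1.\]
The hyperbolic sine of the distance to it is $|P|/r$. This is bounded at $(0,1)$ and at $(0,1/h)$, so $a=O(h)$, $d=O(1)$ and $|v|\to1$. Evaluating at the outer ends of the segments gives
\[|v\cdot y+d|\leq Ch,\qquad|v\cdot x+a/h|\leq Ch\]
for $y\in E_-$ and for the $x$ attached to $\Sigma$. For two parallel slabs of width $O(h)$, the one-dimensional case of \eqref{hs} gives $\rho_L\leq Ch^{1/2}$. Summing over $\Sigma$ contradicts \eqref{noloss}.
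\qed

\subsection{The main proof}
Put $\eta=\eta_0/100$ and take $H$ from Proposition \ref{cusps}. Let $L_0\geq2H/\eta_0$ be a large constant, and let $\nu$ be given by Lemma \ref{porous} for $H+1$ and $L_0$. Remove from $\mc A$ the light sets of Propositions \ref{cusps} and \ref{longstay}, and make a step of length $L=\tau/2$ avoiding them. We obtain a pair $(E_+,E_-)$ satisfying \eqref{noloss}. On $[0,L]$, each of its geodesics spends a time at most $2\eta L$ at depth larger than $H$, and each stay has length at most $2\eta L$. Note that the holes of $g_\pm^{-1}\Lambda$ at scales $e^{-j}$, $j\leq L-C$, give holes of $E_\pm$ of half the radius.

Let $E_+'$ be the set of $x\in E_+$ such that $g_+^{-1}\Lambda$ is $\nu$-line porous at $(x,e^{-j})$ for at least $L/4$ integers $j\in[0,L]$. By Lemma \ref{porous}, $E_-$ is $\nu/2$-porous at each of its points for at least $(1-3\eta)L$ scales. Theorem \ref{fup} gives $\rho_L(E_+',E_-)\leq Ce^{-cL}$.

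Let $x\in E_+\setminus E_+'$. By Lemma \ref{porous}, the stays of $c_x^+$ which have length at least $2L_0$ and lie in $[0,L]$ cover a length at least $L/2$. By Vitali's lemma we select disjoint ones of total length at least $L/4$, and we round their endpoints inwards to integers. The number of possible families is $e^{o_{L_0}(1)L}$, where $o_{L_0}(1)\to0$ as $L_0\to\infty$. We split $E_+\setminus E_+'$ according to this family.

Call an interval $I$ of the family \emph{bad} for a geodesic if the depth of this geodesic exceeds $\eta_0|I|$ somewhere on $I$. The geodesic then spends a time at least $\eta_0|I|/2$ of $I$ at depth larger than $H$. So its bad intervals have total length at most $4\eta L/\eta_0=L/25$. We split both sets further according to their bad intervals, which costs a factor at most $4^{L/L_0}$. In each resulting pair, Lemma \ref{stay} applies to at most $L/L_0$ disjoint intervals, of total length at least $L/10$. Lemma \ref{product} yields
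\[\rho_L(E_+\setminus E_+',E_-)\leq Ce^{o_{L_0}(1)L-cL/10},\]
where $c$ does not depend on $L_0$. For $L_0$ large, the two estimates contradict \eqref{noloss}. This proves Theorem \ref{main}.
\qed

\section{Applications to Poincar\'e series and zeta functions}

\textsl{Proof of Corollary \ref{zeta}}: as in \cite{GM}, we expand $e^{-\la d}$ for large $d$ in terms of the resolvent kernels of $\hh^{n+1}$ at the parameters $\la+j$, $j=0,1,\dots$. The coefficients are holomorphic off the real axis. In $\Re(\la)>\frac n2-\beta$, the Poincar\'e series is then a finite combination of the kernels of $R(\la+j)$, plus a convergent series. Its non-real poles in this half-plane are therefore resonances, which proves (1). For (2), the non-real zeros of $Z(\la)$ are resonances by \cite{BJP}. In both cases the real divisors in the half-plane are finite in number, since the functions are meromorphic on $\cc$ and the defining series or product converges for $\Re(\la)>n$.
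\qed

\begin{remark}
For a convex co-compact manifold of even dimension, the divisor formula of \cite[Th. 1.2]{G} shows in the same way that $\det S(\la)$ has finitely many zeros and poles in $|\Re(\la)-n/2|<\beta$. The derivative of the generalized Krein function thus extends holomorphically to a strip around $\rr$.
\end{remark}

\section{Appendix - Proof of Lemma \ref{high}}

We work in a cusp chart of rank $k$ and write $f$ for the distribution in this chart. Choose $\varphi_0\in C_0^\infty(\rr^n)$ whose translates under $\Gamma_\infty$ sum to $1$ near $\Lambda\setminus\{\infty\}$, and put $f_0=\varphi_0f$. Take a fixed dilation $g_0$ with $\supp\varphi_0\subset g_0B_{1/4}$. Every $g$ within distance $c/T$ of $g_0$ belongs to $\mc A$, and satisfies $\|f_0\|_{H^{-N}}\leq Cm(g)$ by \eqref{change}. Hence
\begin{equation}\label{fzero}
\|f_0\|_{H^{-N}}^2\leq CT^{\dim G}\mc M(\mc A).
\end{equation}

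We first describe $f$ as a distribution on the sphere, including the point $\infty$. If $k<n$, let $f'=\sum_{\gamma\in\Gamma_\infty}\gamma_*f_0$. The sum converges on the sphere since $2\sigma>k$. If $k=n$, write $f=c_0+\Delta F$ on $\rr^n$, with $F$ periodic and
\[|c_0|+\|F\|_{H^{2-N}_{\rm loc}}\leq C\|f_0\|_{H^{-N}}.\]
Define $f'$ by $\cjg f',\psi\cjd=c_0\,{\rm FP}\!\int\psi+\cjg F,\Delta\psi\cjd$, where the finite part is taken by analytic continuation in $\la$. In both cases the Poisson transform of $f'$ satisfies \eqref{outgoing}. The difference $f-f'$ is supported at $\infty$, so its Poisson transform is $r^\la$ times a polynomial in $(z,r)$. By \eqref{outgoing} this polynomial vanishes, and $f=f'$.

Let $g$ be one of the predecessors in the statement, with $g(0,1)=(z_0,Y)$. Then $T^A<Y\leq T^{A+1}$. Let $\varphi\in C_0^\infty(B_1)$ satisfy $\|\varphi\|_{H^N}\leq1$, and set
\[\psi=|(g^{-1})'|^\la\varphi\circ g^{-1},\qquad d(z)=Y+|z-z_0|.\]
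On $\supp\psi$, the factor $|(g^{-1})'|$ is comparable to $Y/d^2$, and the derivatives of order $j$ of its logarithm are $O(d^{-j})$. We bound the derivatives of $\varphi$ of order at most $n+2$ in $L^\infty$, and the others in $L^2$. On a ball $B$ of fixed radius centred at $z$, this gives
\[\|\psi\|_{H^N(B)}\leq C(Y/d^2)^\sigma,\qquad\|\Delta\psi\|_{H^{N-2}(B)}\leq C(T/d)^2(Y/d^2)^\sigma.\]
The trapped $g$ with $Y$ in a dyadic interval form a set of volume $O(Y^{-k})$ in $\Gamma\backslash G$.

If $k<n$, summing over $\Gamma_\infty$ gives $m(g)\leq CY^{k-\sigma}\|f_0\|_{H^{-N}}$. Since $k-2\sigma\leq-1/2$, the total mass is $O(T^{-A/2})\|f_0\|^2_{H^{-N}}$.

If $k=n$, we get in the same way $|\cjg F,\Delta\psi\cjd|\leq CT^2Y^{n-\sigma-2}\|f_0\|_{H^{-N}}$. For the constant term, let $p=g^{-1}\infty$. If $|p|\geq e^L$, then by \eqref{depth} the depth would increase by at least $L-\log2$ during the first $L$ units of the segment of $g$. This is impossible, as $g$ is a predecessor of an element of $\mc A$ and $b(g)>A\tau$. So $|p|\leq T^{1/2}$, and
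\[{\rm FP}\!\int\psi=(Y\cjg p\cjd^2)^{n-\la}\,{\rm FP}\!\int\varphi(z)|z-p|^{2\la-2n}dz.\]
We use $N/2$ times the identity $\sum\partial_{z_i}^2|z|^{s+2}=(s+2)(s+n)|z|^s$, with $\Im s=T$. This bounds the last expression by $CY^{n-\sigma}(\cjg p\cjd/T)^N\leq CY^{n-\sigma}T^{-N/2}$. Since $Y^{n-2\sigma}=T^{o(1)}$, the total mass is at most $T^{o(1)}(T^{4-4A}+T^{-N})\|f_0\|_{H^{-N}}^2$.

There are finitely many cusps, so \eqref{fzero} gives the lemma for $A$ and $N$ large.
\qed

\begin{thebibliography}{vdBS}
\bibitem[vdBS]{vdBS} E. van den Ban, H. Schlichtkrull, \emph{Asymptotic expansions and boundary values of eigenfunctions on Riemannian symmetric spaces}, J. Reine Angew. Math. 380 (1987).
\bibitem[BJP]{BJP} D. Borthwick, C. Judge, P. Perry, \emph{Selberg's zeta function and the spectral geometry of geometrically finite hyperbolic surfaces}, Comment. Math. Helv. 80 (2005).
\bibitem[BD]{BD} J. Bourgain, S. Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. 187 (2018).
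\bibitem[Bo]{Bo} B. Bowditch, \emph{Geometrical finiteness for hyperbolic groups}, J. Funct. Anal. 113 (1993).
\bibitem[BO]{BO} U. Bunke, M. Olbrich, \emph{Group cohomology and the singularities of the Selberg zeta function associated to a Kleinian group}, Ann. of Math. 149 (1999).
\bibitem[Co]{Co} A. Cohen, \emph{Fractal uncertainty in higher dimensions}, arXiv:2305.05022.
\bibitem[CD]{CD} A. Cohen, S. Dyatlov, preprint, arXiv:2609.30261.
\bibitem[CLT]{CLT} A. Cohen, Z. Li, Z. Tao, \emph{Escape of mass for finite-area hyperbolic surfaces}, arXiv:2610.37573.
\bibitem[Cu]{Cu} T. Cunningham, \emph{Microlocal analysis and spectral gap for complex hyperbolic manifolds}, arXiv:2609.28853.
\bibitem[DuZ]{DuZ} X. Du, R. Zhang, \emph{Sharp $L^2$ estimates of the Schr\"odinger maximal function in higher dimensions}, Ann. of Math. 189 (2019).
\bibitem[DJ]{DJ} S. Dyatlov, L. Jin, \emph{Resonances for open quantum maps and a fractal uncertainty principle}, Comm. Math. Phys. 354 (2017).
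\bibitem[DZa]{DZa} S. Dyatlov, J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. 26 (2016).
\bibitem[DZw]{DZw} S. Dyatlov, M. Zworski, \emph{Fractal uncertainty for transfer operators}, Int. Math. Res. Not. (2020).
\bibitem[G]{G} C. Guillarmou, \emph{Generalized Krein formula, determinants and Selberg zeta function in even dimension}, Amer. J. Math. 131 (2009).
\bibitem[GM]{GM} C. Guillarmou, R. Mazzeo, \emph{Resolvent of the Laplacian on geometrically finite hyperbolic manifolds}, Invent. Math. 187 (2012).
\bibitem[GZ]{GZ} L. Guillop\'e, M. Zworski, \emph{Upper bounds on the number of resonances for non-compact Riemann surfaces}, J. Funct. Anal. 129 (1995).
\bibitem[Ho]{Ho} L. H\"ormander, \emph{The analysis of linear partial differential operators I}, Springer, 1983.
\bibitem[JZZ]{JZZ} L. Jin, A. Zhang, H. Zhang, \emph{Quantitative FUP and spectral gap for quasi-Fuchsian group}, arXiv:2601.19663.
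\bibitem[KM]{KM} E. Kim, N. Miller, \emph{Semiclassical measures on hyperbolic manifolds}, arXiv:2503.01528.
\bibitem[KR]{KR} P. Koskela, S. Rohde, \emph{Hausdorff dimension and mean porosity}, Math. Ann. 309 (1997).
\bibitem[LO]{LO} M. Lee, H. Oh, \emph{Properness and finiteness of totally geodesic submanifolds in the convex core}, arXiv:2511.09377.
\bibitem[MM]{MM} R. Mazzeo, R. Melrose, \emph{Meromorphic extension of the resolvent on complete spaces with asymptotically constant negative curvature}, J. Funct. Anal. 75 (1987).
\bibitem[PP]{PP} S. Patterson, P. Perry, \emph{The divisor of Selberg's zeta function for Kleinian groups}, Duke Math. J. 106 (2001).
\bibitem[Sj]{Sj} J. Sj\"ostrand, \emph{Singularit\'es analytiques microlocales}, Ast\'erisque 95 (1982).
\bibitem[SU]{SU} B. Stratmann, M. Urba\'nski, \emph{The box-counting dimension for geometrically finite Kleinian groups}, Fund. Math. 149 (1996).
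\bibitem[Su]{Su} D. Sullivan, \emph{Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math. 153 (1984).
\bibitem[Tu]{Tu} P. Tukia, \emph{The Hausdorff dimension of the limit set of a geometrically finite Kleinian group}, Acta Math. 152 (1984).
\bibitem[W]{W} T. Wolff, \emph{Decay of circular means of Fourier transforms of measures}, Int. Math. Res. Not. (1999).
\end{thebibliography}

\end{document}
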